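\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\SA}{\mathrm{SA}}
\newcommand{\bs}{\mathbf{s}}

\begin{document}

\title[Von Neumann's inequality for commuting triples]{Entropy and von Neumann's inequality for triples of commuting matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that three commuting contractive matrices can violate von Neumann's inequality by a factor of $c(\log N)^{0.76}$ on scalar polynomials of degree $N$. The known upper bound is $C\log N$. The exponent comes from a general theorem that turns entropy estimates for positive trigonometric polynomials into obstructions to dilation.
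\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Let $T=(T_1,\ldots,T_k)$ be commuting contractions on a Hilbert space $H$. Commuting unitaries $U=(U_1,\ldots,U_k)$ on a larger space form a \emph{unitary $N$-dilation} of $T$ if $p(T)=P_Hp(U)|_H$ for all polynomials $p$ of degree at most $N$. They form a \emph{unitary dilation} if this holds in every degree. McCarthy and Shalit \cite{MS} proved that a tuple of matrices has a unitary dilation exactly when it has finite dimensional unitary $N$-dilations for all $N$. An $N$-dilation gives von Neumann's inequality $\|p(T)\|\le\|p\|_\infty$ in degree $N$, where the supremum is over $\mb{T}^k$.

Every commuting pair of contractions has a unitary dilation \cite{Ando}, while for triples even the inequality can fail \cite{CD,Var}. In this paper we ask by how much.

\begin{definition}
For a polynomial $p$ in three variables, let $\|p\|_{\SA}$ be the supremum of $\|p(T)\|$ over all commuting triples of contractions. Let $K(N)$ be the least constant such that $\|p\|_{\SA}\le K(N)\|p\|_\infty$ whenever $\deg p\le N$.
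\end{definition}

Whether $K(N)$ is bounded was a long-standing problem; see \cite[Chapter 1]{Pisier} and \cite{HW}. Hartz \cite{Hartz} proved that $K(N)\le C\log(N+1)$. For $n\times n$ matrices, Daher obtained the inequality with the constant $C(\log(n+1))^3$ in every degree \cite[Corollary 4.21]{Pisier}. The recent preprint \cite{Triples} announces that $K(N)$ is unbounded. We have not had access to its full text, so we make no comparison with its methods or rates, and we use nothing from it.

\subsection{The growth of the constant}

Our main result is the following.

\begin{theorem}\label{thm:main}
There is $c>0$ such that $K(N)\ge c(\log N)^{0.76}$ for all $N\ge2$.
\end{theorem}

Thus the growth of $K(N)$ lies between $(\log N)^{0.76}$ and $\log N$. We have not been able to determine the exact exponent.

The examples can be taken to be matrices of polynomial size.

\begin{corollary}\label{cor:matrices}
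For every $N\ge2$ there are commuting contractive matrices $T_1,T_2,T_3$ of size at most $8N^3$, and a polynomial $p\ne0$ of degree at most $N$, such that
\[ \|p(T)\|\ge c'(\log N)^{0.76}\|p\|_\infty . \]
Here $c'>0$ is absolute. In particular, if $X^{-1}TX$ has a unitary $N$-dilation, then $\|X\|\|X^{-1}\|\ge c'(\log N)^{0.76}$.
\end{corollary}

\begin{proof}
Choose $T$ and $p$ with $\deg p\le N$, $\|p\|_\infty=1$ and $\|p(T)\|>K(N)/2$. Let $p_i$ be the homogeneous parts of $p$. Apply Bernstein's inequality to $\lambda\mapsto p(\lambda T)$. After multiplying $T$ by a unimodular scalar, we find a unit vector $\xi$ with
\[ \Big\|\sum_i\Big(1-\frac{i}{2N}\Big)p_i(T)\xi\Big\|>K(N)/4 . \]
Let $S$ be the nilpotent shift on $\mb{C}^{2N}$, and let $e$ be a unit vector with equal entries. Then $\langle S^ie,e\rangle=1-i/(2N)$ for $i\le N$. Now restrict the triple $T\otimes S$ to the invariant subspace generated by $\xi\otimes e$, which has dimension at most $(2N)^3$.
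\end{proof}

By homogenization, Theorem \ref{thm:main} also gives the same lower bound for homogeneous polynomials in four variables. There too the known upper bound is $C\log(N+1)$ \cite{Hartz}.

\subsection{An entropy criterion}

All integrals over tori are taken with respect to normalized Haar measure. For probability densities $\rho,\nu$ we write $D(\rho\,\|\,\nu)=\int\rho\log(\rho/\nu)$.

\begin{definition}
Let $\{j,i,i'\}=\{1,2,3\}$. We denote by $\cM_j$ the set of non-negative trigonometric polynomials on $\mb{T}^3$ all of whose non-zero frequencies $\kappa$ satisfy $\kappa_i\kappa_{i'}<0$.
\end{definition}

Once $z_j$ is fixed, a member of $\cM_j$ is a multiple of a representing measure for the origin of the bidisc. Section \ref{sec:entropy} contains the proof of the next theorem. Informally, it says that a density which is close to all three classes, compared with its distance from the constant density, forces $K(N)$ to grow quickly.

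\begin{theorem}\label{thm:entropy}
Let $\rho\in\cM_1$, $\nu_2\in\cM_2$ and $\nu_3\in\cM_3$ have integral $1$. Suppose that $\rho$ is not constant, that its non-zero frequencies satisfy $\kappa_1\ne0$, and that
\[ \theta=\frac{D(\rho\,\|\,\nu_2)+D(\rho\,\|\,\nu_3)}{D(\rho\,\|\,1)} \]
is finite. Then for every $0<\omega<3/(3+\theta)$ there is $c>0$ such that $K(N)\ge c(\log N)^\omega$ for all $N\ge2$.
\end{theorem}

The obvious choice $\rho=\nu_2=1+\Re(z_1z_2\bar z_3)$, $\nu_3=1$ has $\theta=1$ and gives every exponent below $3/4$. The value $\theta=1$ is also what orthogonality suggests, because no non-zero frequency is allowed in all three classes. Entropy is not quadratic, however. In Section \ref{sec:example} we give an example with $\theta<18/19$, which proves Theorem \ref{thm:main}.

\subsection{The method}

We regard the transfer function realization of a polynomial as a flow on the lattice $\mb{N}^3$. A weighted Fourier coefficient of the polynomial is bounded by fluxes through the surface on which a second coordinate becomes large. The classes $\cM_j$ allow us to bound the sum of many weighted fluxes by counting lattice paths. We then construct one bounded polynomial for which these coefficients are large on average.

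Some of the ingredients have older models. Cutting at the second of three coordinates imitates the cubic examples of Crabb and Davie \cite{CD} and Dixon \cite{Dixon}. Damping by exponentials of analytic completions, as in Lemma \ref{lem:phi}, is familiar from the work of Jones \cite{Jones}. The search for an example with $\theta<1$ was suggested by the failure, found by Szab\'o and Tardos \cite{ST}, of the expected exponent in a three dimensional Erd\H{o}s--Szekeres problem.

\section{Proof of Theorem \ref{thm:entropy}}\label{sec:entropy}

We use two known results. The first is Agler's theorem \cite{Agler}. If $\|p\|_{\SA}\le1$, then there are a Hilbert space $H=H_1\oplus H_2\oplus H_3$, with coordinate projections $P_j$, and a unitary $\left(\begin{smallmatrix}A&B\\C&p(0)\end{smallmatrix}\right)$ on $H\oplus\mb{C}$, such that
\begin{equation}\label{eq:real}
p(z)=p(0)+CZ(I-AZ)^{-1}B,\qquad Z=\textstyle\sum_jz_jP_j .
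\end{equation}
The second is that every strictly positive trigonometric polynomial on $\mb{T}^3$ equals $\|G\|^2$ for some analytic polynomial $G$ with values in a finite dimensional Hilbert space \cite{Dritschel}. The polynomials $f,g,G$ below may be vector valued in this sense.

\subsection{Flows on the lattice}

Let $\mb{N}=\{0,1,\ldots\}$. We call the points of $\mb{N}^3$ \emph{sites}. An \emph{edge} $e=(\gamma,j)$ goes from its \emph{tail} $\gamma$ to its \emph{head} $\gamma+e_j$, and a \emph{path} is a sequence of consecutive edges. We write $\partial F$ for the set of edges entering a set of sites $F$.

Inequalities between triples, strict or not, are meant in every coordinate. A \emph{down-set} is a set of sites closed under decreasing coordinates, and its complement is an \emph{up-set}. A polynomial has \emph{degree $<\alpha$} if all its exponents are $<\alpha$. For a triple $R$ of positive integers put
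\begin{align*}
G^{[R]}(z)&=G(z_1^{R_1},z_2^{R_2},z_3^{R_3}),\\
\cT_j(R)&=\{\gamma:\gamma_i<R_i\text{ for both }i\ne j\},\\
J(R)&=\{\gamma:\gamma_i\ge R_i\text{ for at least two values of }i\}.
\end{align*}
An integer $\ell$ used in place of a triple means $(\ell,\ell,\ell)$.

Fix a contraction $[A\ B]:H\oplus\mb{C}\to H$. Everything below applies both to $[A\ B]$ and to $[A^*\ C^*]$ from (\ref{eq:real}). We consider formal series $x=\sum x(\gamma)z^\gamma$ with coefficients in $\mathcal{G}\otimes H$, where $\mathcal{G}$ is an auxiliary Hilbert space and $A,P_j$ act on the second factor.

We identify $x$ with the function on edges given by $x_{(\gamma,j)}=P_jx(\gamma)$. Thus $x$ has a restriction $x|_\cE$ to any set of edges $\cE$, and a \emph{flux} $\|x\|_\cE^2=\sum_{e\in\cE}\|x_e\|^2$ through it. When $\cE$ is omitted, the sum is over all edges. For a polynomial $S$, called the \emph{source}, put
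\[ \cW S=(I-AZ)^{-1}S . \]
The following facts will be used repeatedly.
\begin{enumerate}
\item[(a)] We have $g\otimes\cW S=\cW(g\otimes S)$ and $(g\otimes x)_e=\sum_\mu \hat g(\mu)\otimes x_{e-\mu}$, where terms outside the lattice are zero.
\item[(b)] If $S$ is carried by edges with heads in an up-set $U$, then $\cW S-S$ vanishes at all sites outside $U$.
\item[(c)] Let $V,Q$ be down-sets, with $Q$ finite. Suppose that $S$ vanishes at all sites outside $V$, and let $x=\cW S$. Let $\cE$ be the set of edges leaving $V$ with head in $Q$. Then $\cW(x|_\cE)$ agrees with $x$ on edges with head in $Q\setminus V$, and vanishes on edges with head in $V$.
\end{enumerate}
The first two are immediate. For (c), let $\tilde x$ be the restriction of $x$ to the edges with head outside $V$. Then $\tilde x-AZ\tilde x$ is the restriction of $x$ to the edges leaving $V$. By (b), the source edges with head outside $Q$ do not affect edges with head in $Q$.

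\begin{lemma}\label{lem:path}
Let $x=\cW S$, and let $F$ be a finite set of sites at which $S$ vanishes. Let $w\ge0$ be a function on the edges with head in $F$ whose sum along every path is at most $b$. Then $\sum_ew(e)\|x_e\|^2\le b\|x\|^2_{\partial F}$.
\end{lemma}

\begin{proof}
At $\gamma\in F$ we have $x(\gamma)=A(Zx)(\gamma)$. So the outgoing flux $\|x(\gamma)\|^2$ is at most the incoming flux $I_\gamma=\|(Zx)(\gamma)\|^2$. Release a mass $\|x_e\|^2$ along each $e\in\partial F$. Let mass arriving at $\gamma\in F$ continue along an outgoing edge $e$ with probability $\|x_e\|^2/I_\gamma$. It stops with the remaining probability, and also upon leaving $F$. By induction, each edge $e$ with head in $F$ carries the mass $\|x_e\|^2$. Now average the hypothesis over the resulting paths.
\end{proof}

We say that $G$ has \emph{$j$-cost at most $b$ in degree $\ell$} if there is a polynomial $G'$ such that $G$ and $G'$ have degree $<\ell$, and $\|G\|^2+\|G'\|^2$ belongs to $\cM_j$ and has integral at most $b$.

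\begin{lemma}\label{lem:tube}
Suppose that $G$ has $j$-cost at most $b$ in degree $\ell$. Let $S$ be carried by edges which enter an up-set $U$ and have their tails in $\cT_j(R)$. Then the flux of $G^{[R]}\otimes\cW S$ out of any down-set $\Omega\supseteq\cT_j(\ell R)$ is at most $b\|S\|^2$.
\end{lemma}

\begin{proof}
Put $\nu=\|G\|^2+\|G'\|^2$, $g=(G\oplus G')^{[R]}$, $x=\cW S$ and $y=g\otimes x$. It suffices to bound the flux of $y$. Since $g\otimes(x-S)=AZy$, we have
\[ \|y(\gamma)\|^2\le\|(Zy)(\gamma)\|^2+\Re\big\langle(g\otimes S)(\gamma),(g\otimes(2x-S))(\gamma)\big\rangle . \]
Sum this over $\Omega\cap[0,n]^3$ for large $n$. No edge enters this set, and it contains the support of $g\otimes S$. So the flux out of it is at most
\[ \Re\sum_\kappa\hat\nu(\kappa)\sum_\gamma\big\langle S(\gamma),(2x-S)(\gamma+R\kappa)\big\rangle, \]
where $R\kappa$ is the coordinatewise product. A non-zero frequency $\kappa$ of $\nu$ has $\kappa_i<0$ for some $i\ne j$. Hence $\gamma+R\kappa\notin\mb{N}^3$ for $\gamma\in\cT_j(R)$, and only $\kappa=0$ contributes. By (b), $x=S$ at the sites in the support of $S$. So the expression equals $\hat\nu(0)\|S\|^2$. Let $n\to\infty$.
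\end{proof}

A \emph{window} is a pair $W=(\alpha,\beta)$ of triples of positive integers with $\alpha<\beta$. Put $F(W)=J(\alpha)\cap\{\gamma<\beta\}$. For $f$ of degree $<\alpha$ define
\[ \Phi(W,f)=\|f\otimes\cW B\|^2_{\partial F(W)} . \]
Let $\Phi'$ be the same quantity for $[A^*\ C^*]$. The flux of $\cW B$ out of a down-set is at most $\|B\|^2$, so $\Phi(W,1)\le1$. Likewise $\Phi'(W,1)\le1$.

\begin{lemma}\label{lem:cut}
Let $p$ be given by (\ref{eq:real}), let $W=(\alpha,2\alpha)$, and put $\tau=2\alpha-1$. If $f,f'$ have degree $<\alpha$, then
\[ \Big|\int_{\mb{T}^3}p(z)\langle f(z),f'(\bar z)\rangle\,\bar z^{\,\tau}\Big|\le\Phi(W,f)^{1/2}\,\Phi'(W,f')^{1/2}. \]
\end{lemma}

\begin{proof}
The integral equals $\sum_{\mu,\mu'<\alpha}\langle\hat f(\mu),\hat f'(\mu')\rangle\hat p(\tau-\mu'-\mu)$. By (\ref{eq:real}), $\hat p(\tau-\mu'-\mu)$ is the sum of $CP_{j_n}A\cdots AP_{j_1}B$ over all paths from $\mu$ to $\tau-\mu'$, where $j_1,\ldots,j_n$ are the directions of the edges. Since $\mu<\alpha\le\tau-\mu'$, each such path contains exactly one edge of $\partial F(W)$. Splitting the product at that edge, we see that the integral is
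\[ \sum_{e\in\partial F(W)}\Big\langle\big(f\otimes(I-AZ)^{-1}B\big)_e,\ \big(f'\otimes(I-A^*Z)^{-1}C^*\big)_{e'}\Big\rangle, \]
where $e'=(\tau-\gamma-e_j,j)$ for $e=(\gamma,j)$. Within the box $\{\gamma\le\tau\}$, the reflection $\gamma\mapsto\tau-\gamma$ exchanges $J(\alpha)$ with its complement. So $e\mapsto e'$ permutes $\partial F(W)$, and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsection{Weights and test functions}

The hypothesis of Theorem \ref{thm:entropy} enters only through the following lemma.

\begin{lemma}\label{lem:weights}
Let $\theta'>\theta$. For arbitrarily large integers $m$ there are integers $M,\ell$ with $m\le M\le m^{1+\theta'/2}$ and $\ell\ge M(M+1)$, a polynomial $G$, and a trigonometric polynomial $0\le\psi\le1$ on $\mb{T}^3$, such that:
\begin{enumerate}
\item In degree $\ell$, $G$ has $1$-cost at most $2$, and its $2$-cost and $3$-cost are at most $M/m$.
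\item The integral of $\psi$ in any one variable is everywhere at most $2/m$.
\item $\int\psi\|G\|^2\ge1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let a tilde denote the exchange of $z_2$ and $z_3$. This preserves $\cM_1$ and exchanges $\cM_2$ with $\cM_3$. On $(\mb{T}^3)^{2n}$ put
\[ \mu_1=\rho^{\otimes n}\otimes\tilde\rho^{\otimes n},\qquad
\mu_2=\nu_2^{\otimes n}\otimes\tilde\nu_3^{\otimes n},\qquad
\mu_3=\nu_3^{\otimes n}\otimes\tilde\nu_2^{\otimes n}. \]
Let $h=D(\rho\,\|\,1)>0$ and fix a small $\eta>0$. Set $m=\lfloor e^{2n(h-\eta)}\rfloor$ and $b=e^{n(\theta h+\eta)}$. By the law of large numbers, the open set
\[ Y=\{\mu_1>m,\ \mu_1<b\mu_2,\ \mu_1<b\mu_3\} \]
has $\mu_1$-measure tending to $1$. For large $n$ choose a continuous function $0\le\chi\le1$, supported in $Y$, with $\int\chi^2\mu_1>1/2$.

Let $\psi$ and $\sigma$ be Fej\'er means of high order of $\chi$ and of $\chi\mu_1+1/2$, respectively. Then $0\le\psi\le1$, $\int\psi\sigma\ge1/2$, and
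\[ \psi\le(1+\mu_1)/m,\qquad 0<\sigma<\min(1+\mu_1,\,1+b\mu_2,\,1+b\mu_3). \]
Now substitute $(z_1^{q^i},z_2^{q^i},z_3^{q^i})$ for the $i$-th triple of variables, with $q$ a large integer. This preserves the pointwise inequalities and the integrals of $\mu_j$ and $\psi\sigma$. The last non-zero triple in a frequency determines the relevant signs. So we now have $\mu_j\in\cM_j$, and no non-zero frequency of $\mu_1$ has a zero coordinate. This gives (2) and (3).

Write $\sigma=\|G\|^2$, and factor the differences $1+\mu_1-\sigma$ and $1+b\mu_j-\sigma$ $(j=2,3)$ in the same way. Then (1) holds with $M=\lceil m(1+b)\rceil$ and any large $\ell$. Finally, $M\le m^{1+\theta'/2}$ when $\eta$ is small and $n$ is large.
\end{proof}

Fix such $m,M,\ell,G,\psi$, and put
\[ E(z)=M^{-1/2}\sum_{i=0}^{M-1}z_1^{M-1-i}(z_2z_3)^i,\qquad \Gamma=E\,G^{[\ell]} . \]
The frequencies of $|E|^2$ are $i(-1,1,1)$ with $|i|<M$. So if $\nu\in\cM_j$ with $j=2$ or $3$, then $|E|^2\nu^{[\ell]}$ lies in $\cM_j$ and has the same integral as $\nu$. Hence $\Gamma$ has $2$-cost and $3$-cost at most $M/m$ in degree $\ell^2$. Also $\int\|\Gamma\|^2=\int\|G\|^2\le2$.

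Put $(m_1,m_2,m_3)=(m,M,M)$ and
\[ \cS=\{(k,t,M+1-t):1\le k\le m,\ 1\le t\le M\}. \]
Take independent variables $\zeta_{j,i}\in\mb{T}$, for $j=1,2,3$ and $1\le i\le m_j$. For $s\in\cS$ write $\zeta^s=(\zeta_{1,s_1},\zeta_{2,s_2},\zeta_{3,s_3})$ and $\sigma_s=\|\Gamma(\zeta^s)\|^2$.

\begin{lemma}\label{lem:phi}
There are trigonometric polynomials $\varphi_s$, $s\in\cS$, in the variables $\zeta_{j,i}$, such that $\varphi_s$ contains no negative power of any $\zeta_{j,i}$ with $i>s_j$, and
\[ \sum_s|\varphi_s|\le11,\qquad\int\varphi_s\sigma_s\ge\frac1{144}. \]
\end{lemma}

\begin{proof}
Put $\epsilon=1/24$ and $\psi_s=\epsilon M^{-1}(|E|^2\psi^{[\ell]})(\zeta^s)$, so that $0\le\psi_s\le\epsilon$. The function $|E|^4$ has degree less than $\ell$ in each variable, and $\int|E|^4\ge2M/3$. By Lemma \ref{lem:weights}, it follows that $\int\psi_s\sigma_s\ge\epsilon/3$. Similarly, the integral of $\psi_s$ in any one of its three variables is at most $2\epsilon/(mM)$.

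Write $s'\prec s$ if $s'\ne s$ and $s'_j\le s_j$ for at least two values of $j$. Any two distinct elements of $\cS$ are related in at least one direction.

Let $s'\prec s$. If $s'\le s$, put $\Psi_{s,s'}=\psi_{s'}$. Otherwise $s'_j>s_j$ for exactly one $j$. In that case obtain $\Psi_{s,s'}$ from $\psi_{s'}$ by doubling the terms with a positive power of $\zeta_{j,s'_j}$ and deleting those with a negative power. In both cases $\Re\Psi_{s,s'}=\psi_{s'}$. Put
\[ \Psi_s=\sum_{s'\prec s}\Psi_{s,s'},\qquad \varphi_s=\psi_s(1-\Psi_s/n)^n, \]
where the integer $n$ exceeds $mM$ and every $\|\Psi_s\|_\infty^2$. The assertion about powers is clear, and
\[ |\varphi_s|\le\psi_s\exp\Big(\frac12-\sum_{s'\prec s}\psi_{s'}\Big). \]

At a given point, let $w_i$ be the sum of $\psi_s$ over those $s$ for which $\sum_{s'\prec s}\psi_{s'}<i$. Since any two distinct indices are related, $w_i^2\le w_i+2iw_i$. Thus $w_i\le2i+1$, and
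\[ \sum_s|\varphi_s|\le e^{1/2}\sum_{i\ge1}(2i+1)e^{1-i}<11 . \]

Integrating $\varphi_s$ in all the variables $\zeta_{j,i}$ with $i>s_j$ amounts to setting them equal to zero. The result is $\psi_s(1-\Psi_s^0/n)^n$, where $\Psi_s^0$ is the corresponding integral of $\sum_{s'\prec s}\psi_{s'}$. As $0\le\Psi_s^0\le n$, Bernoulli's inequality shows that this is at least $\psi_s-\epsilon\Psi_s^0$. Each $\psi_{s'}$ with $s'\ne s$ has a variable on which $\sigma_s$ does not depend. Hence $\int\Psi_s^0\sigma_s\le2\epsilon\int\sigma_s\le4\epsilon$, and
\[ \int\varphi_s\sigma_s\ge\epsilon/3-4\epsilon^2=1/144. \qedhere \]
\end{proof}

Let $d_0$ bound the absolute values of all exponents occurring in the $\varphi_s$ and the $\varphi_s\sigma_s$. Fix an integer $L\ge\max(\ell^2,2d_0+1)$.

\subsection{Subdividing a window}

Let $W=(\alpha,\beta)$ be a window such that
\[ \beta_j=\alpha_j\Lambda_j^{m_j},\qquad\Lambda_j=L^2\lambda_j, \]
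with integers $\lambda_j\ge2$. We call the numbers $R_{j,i}=\alpha_j\Lambda_j^{i-1}$, $1\le i\le m_j$, the \emph{units} of $W$. For $s\in\cS$ put
\[ R^s=(R_{1,s_1},R_{2,s_2},R_{3,s_3}),\qquad W_s=(LR^s,L\lambda R^s). \]
The next proposition is the main step. The sum has $mM$ terms, but the bound is of order $M$.

\begin{proposition}\label{prop:step}
If $f$ has degree $<\alpha$, then
\[ \sum_{s\in\cS}\Phi\big(W_s,\Gamma^{[R^s]}\otimes f\big)\le300M\,\Phi(W,f). \]
\end{proposition}

\begin{proof}
The left side is defined, since $\Gamma^{[R^s]}\otimes f$ has degree $<\ell^2R^s\le LR^s$. Put $x=f\otimes\cW B$ and $\Phi=\Phi(W,f)$. The source $f\otimes B$ vanishes on $F(W)$, so Lemma \ref{lem:path} applies to $x$ and $F(W)$.

For $s=(k,t,M+1-t)$ write $R=R^s$ and
\[ Q=\{\gamma<\Lambda R\},\qquad F^s=J(R)\cap Q\subseteq F(W). \]
We often suppress the dependence on $s$. Call the coordinate $j$ of a site \emph{active} for $s$ if $R_j\le\gamma_j<\Lambda_jR_j$. An active first coordinate determines $k$, and an active second or third coordinate determines $t$. Since $s_2$ increases and $s_3$ decreases with $t$, we have:
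\begin{itemize}
\item[$(*)$] For a given path, there is at most one $t$ for which the second and third coordinates are simultaneously active at some site of the path.
\end{itemize}

\emph{Step 1: the edges entering $F^s$.} The tail of an edge of $\partial F^s$ has exactly one active coordinate $j$, and lies in $\cT_j(R)$. This splits $\partial F^s$ into three sets $\partial^s_1,\partial^s_2,\partial^s_3$.

For a given path, count the pairs $(e,s)$ with $e\in\partial^s_2$ on the path. If $e$ has direction $1$, its head has first coordinate $R_{1,k}$. So $k$ determines $e$, and then $t$; this gives at most $m$ pairs. If $e$ has direction $3$, then $t$ is determined by $(*)$, and again there are at most $m$ pairs. The same count holds for $\partial^s_3$. By Lemma \ref{lem:path},
\begin{equation}\label{eq:23}
\sum_s\|x\|^2_{\partial_2^s\cup\partial_3^s}\le4m\Phi .
\end{equation}

For $1\le n\le M$ consider the down-sets
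\[ V=\cT_1(nMR),\qquad V^+=\cT_1((n+1)MR)\subseteq\cT_1(\ell R). \]
Let $S_0$ be the restriction of $x$ to the edges of $\partial F^s$ with tail in $V^+\setminus V$. These edges belong to $\partial_2^s\cup\partial_3^s$, and different values of $n$ give disjoint sets of edges. By (\ref{eq:23}), we may fix one $n$, the same for all $s$, such that
\begin{equation}\label{eq:shell}
\sum_sM\|S_0\|^2\le4m\Phi .
\end{equation}

\emph{Step 2: splitting the flow.} Let $S_1$ be the restriction of $x$ to the edges of $\partial F^s$ with tail in $V$. For $j=2,3$, let $S_j$ be its restriction to the edges of $\partial_j^s$ with tail outside $V$. Put $x^j=\cW S_j$ for $0\le j\le3$. Let $X$ be the restriction of $x$ to the edges with head in $F^s$.

By (c), $X=x^1+x^2+x^3$ on edges with head in $Q$. If $e\in\partial F(W_s)$ and $0\le\mu\le(\ell^2-1)R$, then $e-\mu$, when it is an edge, has its head in $F^s$. Therefore
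\begin{equation}\label{eq:three}
\Phi(W_s,\Gamma^{[R]}\otimes f)\le3\sum_{j=1}^3\|\Gamma^{[R]}\otimes x^j\|^2_{\partial F(W_s)} .
\end{equation}
All edges of $\partial F(W_s)$ leave the down-set $\Omega=\mb{N}^3\setminus J(LR)$, which contains each $\cT_j(\ell^2R)$. By Lemma \ref{lem:tube} and (\ref{eq:23}),
\begin{equation}\label{eq:easy}
\sum_s\sum_{j=2,3}\|\Gamma^{[R]}\otimes x^j\|^2_{\partial F(W_s)}\le\frac Mm\cdot4m\Phi=4M\Phi .
\end{equation}

For $j=1$ we apply the two factors of $\Gamma$ separately. Put $y=E^{[R]}x^1$. Its source $E^{[R]}S_1$ is supported in $V^+$. Let $\cE$ be the set of edges leaving $V^+$ with head in $Q$. The values of $G^{[\ell R]}\otimes y$ on $\partial F(W_s)$ involve $y$ only on edges with head in $Q\cap J(\ell R)\subseteq Q\setminus V^+$. On such edges $y=\cW(y|_\cE)$, by (c). Lemma \ref{lem:tube}, with $\ell R$ in place of $R$, gives
\begin{equation}\label{eq:one}
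\|\Gamma^{[R]}\otimes x^1\|^2_{\partial F(W_s)}\le2\|y\|^2_\cE .
\end{equation}

\emph{Step 3: the flux through $\cE$.} On edges with tail in $V^+$ and head in $Q$ we have $x^1=X-x^0$. Hence
\begin{equation}\label{eq:y}
\|y\|_\cE^2\le2\|E^{[R]}X\|_\cE^2+2\|E^{[R]}x^0\|_\cE^2 .
\end{equation}
The exponents of $E^{[R]}$ are $\pi_i=((M-1-i)R_1,iR_2,iR_3)$, for $0\le i<M$. The edges in $\cE-\pi_i$ all leave one down-set, so a path contains at most one of them. Also $x^0$ vanishes on edges with head outside $J(R)$, and equals $S_0$ on $\partial F^s$. The Cauchy--Schwarz inequality, and Lemma \ref{lem:path} for $x^0$ and $F^s$, give
\begin{equation}\label{eq:x0}
\|E^{[R]}x^0\|^2_\cE\le\sum_i\|x^0\|^2_{\cE-\pi_i}\le M\|S_0\|^2 .
\end{equation}

The edges of $\cE$ have direction $2$ or $3$. Let $\cE_2$ consist of those of direction $2$. Consider the edges of direction $2$ whose head lies in $F^s$ and has second coordinate $((n+1)M-i)R_2$. This coordinate is active. Let $I_i^s$ be the set of these edges whose head has three active coordinates, and let $O_i^s$ be the set of the remaining ones.

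For $e\in\cE_2$ we have
\[ (E^{[R]}X)_e=M^{-1/2}\sum_iX_{e-\pi_i}, \]
and the $i$-th term vanishes unless $e-\pi_i\in I_i^s\cup O_i^s$. The first coordinate of the head of $e-\pi_i$ lies in $[0,R_1)$ for at most one $i$, and the third lies in $[0,R_3)$ for at most one $i$. So at most two terms come from the sets $O_i^s$. It follows that
\[ \|E^{[R]}X\|^2_{\cE_2}\le\sum_{i=0}^{M-1}\Big(\frac4M\|x\|^2_{O_i^s}+2\|x\|^2_{I_i^s}\Big). \]

Fix $i$ and a path. For each $t$, the path has at most one edge of direction $2$ whose head has the prescribed second coordinate. Here we use that $n$ does not depend on $s$.

By $(*)$, and because an active first coordinate determines $k$, there is at most one pair $(e,s)$ with $e\in I_i^s$ on the path. Among the pairs with $e\in O_i^s$, at most $M$ have an active first coordinate, one for each $t$. By $(*)$, at most $m\le M$ have an active third coordinate. Lemma \ref{lem:path} now gives
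\[ \sum_s\|E^{[R]}X\|^2_{\cE_2}\le M\Big(\frac4M\cdot2M+2\Big)\Phi=10M\Phi . \]

The same bound holds for direction $3$. Together with (\ref{eq:shell}), (\ref{eq:y}) and (\ref{eq:x0}), this yields $\sum_s\|y\|_\cE^2\le48M\Phi$. By (\ref{eq:three}), (\ref{eq:easy}) and (\ref{eq:one}), the sum in the proposition is at most $3(4+96)M\Phi$.
\end{proof}

\subsection{Iteration}

We now finish the proof of Theorem \ref{thm:entropy}. We subdivide $r=3q$ times, permuting the roles of the coordinates cyclically from one step to the next. This is legitimate, because the definition of $\Phi$ is symmetric in the coordinates. Let $(m_1^{(i)},m_2^{(i)},m_3^{(i)})$ be the permutation of $(m,M,M)$ used at step $i$, and define
\[ \lambda_j^{(r)}=2,\qquad\lambda_j^{(i-1)}=\big(L^2\lambda_j^{(i)}\big)^{m_j^{(i)}} . \]
Start from the window $(1,\lambda^{(0)})$. Since $m_j^{(i)}\ge2$, we have
\[ \log\big(L^4\lambda_j^{(i-1)}\big)\le m_j^{(i)}\log\big(L^4\lambda_j^{(i)}\big), \]
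and therefore
\begin{equation}\label{eq:degree}
\log\lambda_j^{(0)}\le(mM^2)^q\log(2L^4).
\end{equation}

There are $(mM)^r$ sequences $\bs=(s^1,\ldots,s^r)$ of choices. Each ends at a window $W_\bs=(\alpha,2\alpha)$. Let $R^1,\ldots,R^r$ be the triples of units chosen along the way, so that $\alpha=LR^r$. Put
\[ f_\bs=\Gamma^{[R^r]}\otimes\cdots\otimes\Gamma^{[R^1]}, \]
with the variables of each factor permuted as required at its step.

The polynomial $(z_1z_2z_3)^{\ell-1}G(1/z)$ satisfies the same cost bounds as $G$, and $(z_1z_2z_3)^{M-1}E(1/z)=E(z)$. So Proposition \ref{prop:step} also holds for $(z_1z_2z_3)^d\Gamma(1/z)$, where $d=M-1+\ell(\ell-1)<L$. The corresponding product is
\[ f'_\bs(z)=z^\delta f_\bs(1/z),\qquad\delta=d(R^1+\cdots+R^r). \]
By induction, $d(R^1+\cdots+R^i)<LR^i$, so $\delta<\alpha$. Applying the proposition $r$ times gives
\[ \sum_\bs\Phi(W_\bs,f_\bs)\le(300M)^r,\qquad\sum_\bs\Phi'(W_\bs,f'_\bs)\le(300M)^r . \]

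Put $\tau=2\alpha-1$ and
\[ h_\bs(p)=\int_{\mb{T}^3}p(z)\,\bar z^{\,\tau-\delta}\,\|f_\bs(z)\|^2 . \]
On the torus, $\langle f_\bs(z),f'_\bs(\bar z)\rangle=z^\delta\|f_\bs(z)\|^2$. Lemma \ref{lem:cut} and the Cauchy--Schwarz inequality show that every polynomial $p$ satisfies
\begin{equation}\label{eq:upper}
\sum_\bs|h_\bs(p)|\le(300M)^r\|p\|_{\SA}.
\end{equation}

It remains to find a bounded $p$ for which the left side is large. For each step $i$, take the function $\varphi_{s^i}$ of Lemma \ref{lem:phi} and substitute $\zeta_{j,l}=z_j^{R_{j,l}}$, using the units of the window subdivided at that step. Let $p_\bs$ be the product of these $r$ functions with $z^{\tau-\delta}$. Summing over $s^r$, then over $s^{r-1}$, and so on, we get
\[ \sum_\bs|p_\bs|\le11^r\quad\text{on }\mb{T}^3 . \]

Fix $\bs$ and a coordinate $j$. Any two of the units occurring in the $r$ steps differ by a factor of at least $L$. Within one step this is clear. All units after step $i$ lie in $[LR^i_j,L\lambda_j^{(i)}R^i_j)$, while the next unit of step $i$ above $R^i_j$, if there is one, is $L^2\lambda_j^{(i)}R^i_j$. This separation has two consequences.

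First, no non-trivial combination of these units with integer coefficients in $[-d_0,d_0]$ vanishes. So the constant term of the product factors, and
\[ h_\bs(p_\bs)=\prod_{i=1}^r\int\varphi_{s^i}\sigma_{s^i}\ge144^{-r}. \]

Second, by Lemma \ref{lem:phi}, negative coefficients occur only at units that are at most $R_j^r$. Their total contribution to an exponent of $z_j$ is at least $-2d_0R_j^r\ge-\alpha_j$. Since $\tau-\delta\ge\alpha$, the function $p_\bs$ is an analytic polynomial. All units are at most $\lambda_j^{(0)}/L$, so its degree in $z_j$ is at most $2\lambda_j^{(0)}$.

Let $p=\sum_\bs\varepsilon_\bs p_\bs$, with independent random signs $\varepsilon_\bs$. Then $\|p\|_\infty\le11^r$, and
\[ \mb{E}\sum_\bs\varepsilon_\bs h_\bs(p)=\sum_\bs h_\bs(p_\bs)\ge(mM/144)^r . \]
By (\ref{eq:upper}), some choice of signs gives $p\ne0$ with
\[ \|p\|_{\SA}\ge(c_0m)^{3q}\|p\|_\infty,\qquad c_0=(144\cdot300\cdot11)^{-1}. \]

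By (\ref{eq:degree}), we conclude that $K(N)\ge(c_0m)^{3q}$ whenever $\log N\ge(mM^2)^q\log(12L^4)$. Keep $m>1/c_0$, $M$ and $L$ fixed, and let $q$ vary. We obtain $K(N)\ge c(\log N)^{\omega_m}$ for all $N\ge2$, where $c>0$ depends on the fixed parameters and
\[ \omega_m=\frac{3\log(c_0m)}{\log(mM^2)}\ge\frac{3\log(c_0m)}{(3+\theta')\log m}. \]
Here $c_0$ is absolute, $m$ can be arbitrarily large, and $\theta'>\theta$ is arbitrary. This proves Theorem \ref{thm:entropy}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:example}

Since $3/(3+18/19)=0.76$, it is enough to find $\rho,\nu_2,\nu_3$ as in Theorem \ref{thm:entropy} with $\theta<18/19$.

\subsection{Three densities on the two-torus}

We first work with variables $(u,v)\in\mb{T}^2$. Let
\[ \rho=\frac{|2+u+v|^2}{6}=1+\Re\Big(\frac23u+\frac23v+\frac13u\bar v\Big). \]
Then $\log\rho=\log(2/3)+2\Re\log(1+(u+v)/2)$. Only the linear terms of the last logarithm pair with $\rho$. (To justify the expansion, replace $u+v$ by $t(u+v)$ and let $t\uparrow1$.) Thus
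\begin{equation}\label{eq:D1}
D(\rho\,\|\,1)=\frac23-\log\frac32=0.26120\ldots
\end{equation}

Next let
\[ \nu_2=\frac{|12+6v-2uv+\bar u|^2}{185}=1+\frac2{185}\Re\big(72v-18uv-2u^2v\big). \]
Note that the frequency $u$ has cancelled. With $X=uv$ and $Y=\bar u$ we have
\[ \nu_2=\frac{144}{185}|1+w|^2,\qquad w=\frac{XY}2-\frac X6+\frac Y{12},\qquad|w|\le\frac34 . \]
The non-constant analytic monomials in $X,Y$ that occur in $\rho$ are $Y$, $XY$ and $XY^2$, with coefficients $1/3$, $1/3$ and $1/6$. Their coefficients in $\log(1+w)$ are $1/12$, $37/72$ and $-37/864$. Hence
\[ \int\rho\log\nu_2=\frac{995}{2592}-\log\frac{185}{144}=0.13333\ldots, \]
and by (\ref{eq:D1}),
\begin{equation}\label{eq:D2}
D(\rho\,\|\,\nu_2)<0.1279 .
\end{equation}

Finally, the integral of $\rho$ with respect to $u$ is
\[ P(v)=1+\frac23\Re v=\frac{|1+av|^2}{3a},\qquad a=\frac{3-\sqrt5}2 . \]
The quotient $\rho/P$ is a continuous probability density. Its Fourier series contains only the constant term and the monomials $u^{\pm1}v^n$, $n\in\mb{Z}$. Moreover,
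\[ D(\rho\,\|\,\rho/P)=\int P\log P=\frac{2a}3-\log(3a)=0.11845\ldots \]
Take a Fej\'er mean $\sigma$ of $\rho/P$ which is uniformly within $\epsilon$ of it, and put $\nu_3=(1-\epsilon)\sigma+\epsilon$. Then $\nu_3\ge(1-\epsilon)\rho/P$. So for small $\epsilon$,
\begin{equation}\label{eq:D3}
D(\rho\,\|\,\nu_3)<0.1186 .
\end{equation}

\subsection{Passing to the three-torus}

Choose an integer $n_0\ge2$ such that $\nu_3$ involves only powers $v^n$ with $|n|<n_0$. Substitute
\[ u=z^\xi,\quad v=z^\eta,\qquad\xi=(n_0,-n_0,1),\quad\eta=(1,1,-3). \]
Since $\xi$ and $\eta$ are linearly independent, this substitution preserves all integrals. We check the three classes in turn.
\begin{itemize}
\item Up to sign, the non-zero frequencies of $\rho$ are $\xi$, $\eta$ and $\xi-\eta=(n_0-1,-n_0-1,4)$. Each has $\kappa_2\kappa_3<0$ and $\kappa_1\ne0$.
\item Those of $\nu_2$ are $\eta$, $\xi+\eta$ and $2\xi+\eta$. Each has $\kappa_1>0>\kappa_3$.
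\item Those of $\nu_3$ have the form $\xi+n\eta$ with $|n|<n_0$. Each has $\kappa_1>0>\kappa_2$.
\end{itemize}
So the hypotheses of Theorem \ref{thm:entropy} hold. By (\ref{eq:D1}), (\ref{eq:D2}) and (\ref{eq:D3}),
\[ \theta<\frac{0.2465}{0.2612}<0.944<\frac{18}{19}. \]
This proves Theorem \ref{thm:main}.

\subsection{Additional remark}

The densities above were chosen so that the integrals could be evaluated by hand, and we do not claim that they are optimal. Theorem \ref{thm:entropy} puts no restriction on their degrees, so any single example with a smaller $\theta$ improves the exponent. We do not know the infimum of the possible values of $\theta$, nor whether $K(N)=o(\log N)$.

\end{document}
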